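\documentclass[10pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setenumerate[0]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Kc}{\mathcal{K}}
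\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\Jf}{\mathfrak{J}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\absBig}[1]{\Bigl\lvert#1\Bigr\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Diophantine equations in thin orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hasse principle for nonsingular forms in many variables, when the variables are restricted to an orbit of a Zariski dense subgroup of $\SL_d(\Z)$ or $\Sp_d(\Z)$. The orbit may be arbitrarily thin.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $d\geq 2$, let $\Gb$ be either $\SL_d$ or, for even $d$, $\Sp_d$, and let $\Gamma$ be a Zariski dense subgroup of $\Gb(\Z)$.
Given a primitive vector $v\in\Z^d$, we write $\Oc=\Gamma v$ and ask for which integers $b$ the equation
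\begin{equation}\label{eq:main}
F(x_1,\dots,x_s)=b,\qquad x_1,\dots,x_s\in\Oc,
\end{equation}
has a solution, where $F$ is an integral form in $sd$ variables.
The index of $\Gamma$ may be infinite, and the orbit can then be very sparse: for any $\delta>0$, some Schottky groups have orbits with only $O(N^\delta)$ points of norm at most $N$.

On such orbits, the affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS} produces values with a bounded number of prime factors, but neither primes nor prescribed values.
Local-global theorems have been obtained for $s=1$ and $F$ linear, beginning with the work of Bourgain and Kontorovich \cite{BK1,BK2,BK3}; see also \cite{Zhang}.
They concern groups or semigroups that are large, either through their critical exponent or because they contain arithmetic subgroups, and Rickards and Stange \cite{RS} showed that congruences need not be the only obstruction.
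On the other hand, Birch \cite{Birch} proved the Hasse principle for nonsingular forms in many integer variables, and Cook and Magyar \cite{CM} did the same for prime variables.
In both cases, the variables range over a set of density $N^{-o(1)}$.
For sets of polynomially small density, the results we know of, such as \cite{Green} or \cite{BB}, deal with diagonal equations.
The purpose of this article is to prove Birch's theorem for $\Oc$, with no assumption on the size of $\Gamma$.

\bigskip

We first describe the local conditions.
An integer $b$ is called \emph{admissible} if, for every $q\geq1$, the congruence $F(x)\equiv b \bmod q$ has a solution in $\Oc^s$.
At the real place, the relevant object is the \emph{limit cone} $\Cc\subset\R^d$ of $\Gamma$, that is, the closure of the union of the attracting lines of its proximal elements.
A form is \emph{nonsingular} if its gradient has no complex zero other than the origin.

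\begin{thm}[Hasse principle in thin orbits]\label{thm:main}
Given $\Gamma$ as above and $D\geq2$, there exists $s_0=s_0(\Gamma,D)$ such that the following holds for every $s\geq s_0$, every primitive $v$, and every nonsingular integral form $F$ of degree $D$ on $(\Z^d)^s$.
\begin{enumerate}
\item If $F\geq0$ on $\Cc^s$, then \eqref{eq:main} has a solution for every sufficiently large admissible integer $b$.
\item Assume that $\Gb=\Sp_d$, or that no finite index subgroup of $\Gamma$ preserves a non-zero closed convex cone containing no line.
If $F$ takes both signs on $\Cc^s$, then \eqref{eq:main} has infinitely many solutions for every admissible integer $b$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} follows from an asymptotic formula of Hardy--Littlewood type, Theorem~\ref{thm:HL}, in which solutions are weighted by the Green function of a random walk.
That formula also covers semigroups preserving a cone, and singular forms of large rank.

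\begin{remark}
A non-zero form of odd degree always takes both signs on $\Cc^s$.
Since $\SL_2=\Sp_2$, it follows that for any non-elementary subgroup of $\SL_2(\Z)$ and any nonsingular form of odd degree in sufficiently many variables, congruences are the only obstruction to \eqref{eq:main}.
\end{remark}

Bourgain, Gamburd and Sarnak \cite{BGS} conjectured that, in the absence of local obstructions, irreducible polynomials take prime values on a Zariski dense subset of a thin orbit.
We obtain this for the orbit $\Oc^s$ of $\Gamma^s$ and nonsingular forms.

\begin{coro}[Prime values]\label{cor:primes}
Let $F$ be a nonsingular integral form of degree $D\geq 2$ on $(\Z^d)^s$, with $s\geq s_0(\Gamma,D)$.
Assume that for every $q$, some value of $F$ on $\Oc^s$ is coprime to $q$.
Then the points $x\in\Oc^s$ such that $\abs{F(x)}$ is prime are Zariski dense in $\R^{sd}$.
\end{coro}

The diagonal case is much easier, but it is worth recording.

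\begin{coro}[Waring's problem]\label{cor:waring}
Let $f$ be a non-zero integral form of degree $D\geq1$ on $\Z^d$, non-negative on $\Oc$.
There exists $k$ such that every sufficiently large multiple of $\gcd f(\Oc)$ is a sum of at most $k$ elements of $f(\Oc)$.
\end{coro}

\begin{example}[Continued fractions]
Let $\mathcal A$ be a finite set of at least two positive integers.
The products of two matrices $\left(\begin{smallmatrix}0&1\\1&a\end{smallmatrix}\right)$, $a\in\mathcal A$, generate a Zariski dense subsemigroup of $\SL_2(\Z)$.
It satisfies condition \eqref{eq:cone} below for the positive quadrant and the $\ell^1$ norm, and the proof of Corollary~\ref{cor:waring} applies to the orbit of $(0,1)$.
Thus, for each $D\geq1$, every large integer is a sum of a bounded number of $D$-th powers of denominators of continued fractions with partial quotients in $\mathcal A$.
\end{example}

Our starting point is the equidistribution theorem of He and de Saxc\'e \cite{HS} for semisimple random walks on the torus, which extends that of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} to reducible actions.
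Applied to the action of $\Gamma$ on polynomials, it gives a power saving for exponential sums over $\Oc$.
The exponent is tiny, whereas the circle method requires it to be large.
For a diagonal form, the savings from the different variables multiply.
The main part of the proof consists in showing that they accumulate for any form of large rank, and this turns out to be a general fact, unrelated to groups.

To state it, fix a scale $N\geq1$ and define the \emph{height} of a real polynomial $P=\sum_{\mf} p_\mf\,\mf$, written as a combination of monomials, by
\[
\hgt(P)=\min_{q\geq1}\ \max\Bigl(q,\ \max_{\mf\neq 1}N^{\deg\mf}\norm{qp_\mf}\Bigr),
\]
where $\norm{\cdot}$ is the distance to the nearest integer.
For $\alpha\in\R$, we also set
\[
H(\alpha)=\min_{q\geq1}\max\bigl(q,N^D\norm{q\alpha}\bigr).
\]
The \emph{strength}, or Schmidt rank, of a rational form $F$ is the least $k$ such that $F=\sum_{l=1}^kB_lB'_l$ for some rational forms $B_l,B_l'$ of positive degree.
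The common zeros of these forms are singular points of $F$, so a nonsingular form in $sd$ variables has strength at least $sd/2$.

\begin{thm}[From Weyl's inequality to Birch's inequality]\label{thm:transfer}
Given $d\geq1$, $D\geq2$ and $c,K>0$, there exists $\rho_0$ such that the following holds for all $A,N\geq1$.
Let $\nu_1,\dots,\nu_s$ be positive measures on $\Z^d\cap[-AN,AN]^d$ such that, for every real polynomial $P$ of degree at most $D$,
\begin{equation}\label{eq:weylhyp}
\absBig{\int e(P(x))\dd\nu_i(x)}\leq A\hgt(P)^{-c}.
\end{equation}
Then, for every integral form $F$ of degree $D$ on $(\Z^d)^s$ with strength at least $\rho_0$, and every $\alpha\in\R$,
\[
\absBig{\int e\bigl(\alpha F(x_1,\dots,x_s)\bigr)\dd\nu_1(x_1)\dotsm\dd\nu_s(x_s)}\ll_{F,A}H(\alpha)^{-K}.
\]
\end{thm}

\subsection{Outline of the proof}
In Section~\ref{sec:weyl}, we deduce from \cite{HS} that the Green function of a suitable random walk on $\Oc$ satisfies \eqref{eq:weylhyp}.

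Sections~\ref{sec:alg} and~\ref{sec:transfer} contain the proof of Theorem~\ref{thm:transfer}.
Weyl differencing is useless on a sparse set.
The Cauchy--Schwarz inequality can still be applied to disjoint groups of variables, but it only retains the monomials involving the largest number of the vectors $x_i$.
These may have small rank even when $F$ is nonsingular, as for $\sum t_i^2+(\sum t_i)^2$.
So in Section~\ref{sec:alg} we rewrite $F$ in terms of boundedly many forms for which this does not happen.
The regularization procedure goes back to Schmidt \cite{Schmidt}; see also Green and Tao \cite{GT}.
The idea of running it according to the number of variables in a monomial is taken from Gowers and Karam \cite{GK}, who treat subsets of a fixed finite field.
It rests on a theorem of Karam \cite{Karam} on subtensors with disjoint indices.
We prove the version we need by the bordering argument of Draisma and Karam \cite{DK}.

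In Section~\ref{sec:transfer}, we estimate the resulting multilinear sums.
As in \cite{BGK} and \cite{HS}, H\"older's inequality allows one to replace each measure by an additive convolution power, which is flat by \eqref{eq:weylhyp}.
One can then count points as Birch does, and a descending induction removes the auxiliary forms.

Finally, in Section~\ref{sec:major}, the major arcs are evaluated using the renewal theorem and strong approximation.

\subsection{Concluding remarks}
\noindent\textit{Number of variables.}
The integer $s_0$ must depend on $\Gamma$: if $\Oc$ has $O(N^\delta)$ points of norm at most $N$, a positive definite form requires $s\geq D/\delta$.
The value given by the proof is very large, and we do not attempt to estimate it.

\smallskip
\noindent\textit{Other groups.}
Orbits of orthogonal groups lie on quadrics, so \eqref{eq:weylhyp} fails for them.
One would have to work in the coordinate ring of the orbit, and this is not done here.

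\subsection{Notation}
\begin{itemize}
\item $e(t)=e^{2i\pi t}$, and $\abs{\cdot}$ is a fixed norm on vectors or matrices.
\item $f\ll g$ and $f=O(g)$ mean that $\abs f\leq Cg$ for some constant $C$, and $f\asymp g$ means $f\ll g\ll f$. Constants never depend on $N$, $\alpha$ or $P$.
\item The vectors $x_1,\dots,x_s$ are called the \emph{blocks} of variables.
\item The \emph{order} $\ord P$ of a polynomial is the largest number of distinct blocks occurring in one of its monomials.
\end{itemize}
We shall use freely that $\hgt(P)\leq N^{\deg P}$, that $H(\alpha)\leq N^D$, and that $H(k\alpha)\asymp_kH(\alpha)$ for every non-zero integer $k$.
In particular,
\begin{equation}\label{eq:lead}
\hgt(\alpha f+P)\gg_f H(\alpha)
\end{equation}
whenever $f$ is a non-zero integral form of degree $D$ and $\deg P<D$.

\section{A Weyl inequality for the random walk}\label{sec:weyl}

In this section, $\Sigma\subset\Gb(\Z)$ is a finite set generating a Zariski dense subgroup of $\Gb$.
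We assume that there is a closed cone $\Kc\subset\R^d$ such that
\begin{equation}\label{eq:cone}
\Kc\cap(-\Kc)=\{0\}\quad\text{and}\quad
\forall g\in\Sigma,\ \forall x\in\Kc,\quad gx\in\Kc,\quad\abs{gx}\geq2\abs{x}.
\end{equation}
Every $\Gamma$ contains such a set, as we shall see in Lemma~\ref{lm:cones}.
Let $\mu$ be the uniform probability on $\Sigma$ and $\lambda>0$ its top Lyapunov exponent.
Fix a primitive vector $v\in\Kc$, and consider the random walk $v_n=g_n\dotsm g_1v$, where the $g_n$ are independent with law $\mu$.
Its Green function is
\[
U(x)=\sum_{n\geq0}\mathbb P[v_n=x].
\]
For a non-negative function $\phi\in C_c^\infty(\R^d\setminus\{0\})$, let
\[
\nu_{N,\phi}=\sum_{x\in\Z^d}U(x)\phi(x/N)\,\delta_x.
\]
The norm doubles at each step, so this measure has mass $O_\phi(1)$.

\begin{prop}[Weyl inequality]\label{pr:weyl}
Given $D\geq1$, there exists $c=c(\Sigma,D)>0$ such that for every $N\geq1$ and every real polynomial $P$ of degree at most $D$,
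\[
\absBig{\int e(P)\dd\nu_{N,\phi}}\ll_{\phi,v}\hgt(P)^{-c}.
\]
\end{prop}

We need the following special case of \cite[Theorem~1.1]{HS}.

\begin{thm}[He--de Saxc\'e]\label{thm:HS}
Let $\mu$ be a finitely supported probability on $\GL_\ell(\Z)$.
Assume that the Zariski closure of the group generated by its support is connected and semisimple, and let $E$ be the algebra it spans.
Write $\R^\ell=\bigoplus_jV_j$, where $V_j$ is the sum of the simple submodules with top Lyapunov exponent $\chi_j$, and assume that all $\chi_j$ are positive.
Let $a_0$ be an integral linear form such that $a_0E=(\R^\ell)^*$.

For every $\eps\in(0,1)$, there exists $C$ with the following property.
If $X\in\R^\ell$, $t\in(0,\frac12)$, $n\geq C\log\frac1t$ and $\abs{\int e(a_0gX)\dd\mu^{*n}(g)}\geq t$, then there is a positive integer $q'\leq t^{-C}$ and a point $X'\in\frac1{q'}\Z^\ell$ such that, for each $j$, the component of $X-X'$ in $V_j$ has norm at most $e^{-(1-\eps)\chi_jn}$.
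\end{thm}

\begin{proof}[Proof of Proposition~\ref{pr:weyl}]
We may assume that $P(0)=0$ and that $Q=\hgt(P)$ is large.
Set $\eps=\frac1{100D}$ and $M=\min(Q^{10},N/\abs v)$.
Since $Q\leq N^D$, we have $\log M\asymp\log Q$.

\noindent\underline{First step: reduction to a fixed number of steps.}\\
Stop the walk when its norm first reaches $N/M$.
Its position is then a primitive vector $w\in\Kc$ with $\abs w\asymp N/M$, and $w=v$ if $M=N/\abs v$.
Earlier times do not contribute to $\nu_{N,\phi}$.
By the Markov property, it suffices to bound, uniformly in $w$,
\[
\sum_{n\geq0}\int\phi(gw/N)\,e(P(gw))\dd\mu^{*n}(g).
\]
Only terms with $n\asymp\log M$ are non-zero.
Those with $\lambda n<(1-\eps)\log M$ are bounded by a negative power of $M$, by the large deviation estimate for $\abs g$ \cite[\S3.3]{HS}.
In the other terms, we expand $\phi$ by Fourier inversion.
The frequencies $\abs\xi>Q^{1/2}$ contribute $O(Q^{-1})$.
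For $\abs\xi\leq Q^{1/2}$, the polynomial $P'(x)=P(x)+\xi\cdot x/N$ has height $Q'$ with
\begin{equation}\label{eq:Qprime}
Q^{1/2}\ll Q'\ll Q^{3/2}.
\end{equation}
It is therefore enough to find $c_1>0$ such that
\begin{equation}\label{eq:fixed}
\absBig{\int e(P'(gw))\dd\mu^{*n}(g)}<Q^{-c_1}
\quad\text{whenever }\lambda n\geq(1-\eps)\log M.
\end{equation}

\noindent\underline{Second step: a random walk on a torus.}\\
For $1\leq j\leq D$, let $u_j(x)$ be the column vector of all monomials of degree $j$ in $x$.
Define the integer matrix $\pi_j(g)$ by $u_j(gx)=\pi_j(g)u_j(x)$, and write $P'(x)=\sum_jp_ju_j(x)$, where the $p_j$ are row vectors.
Then
\[
P'(gw)=\sum_j\tr\bigl(\pi_j(g)X_j\bigr),\qquad X_j=u_j(w)\,p_j.
\]
Let $\Sigma$ act on tuples of matrices by $(X_j)\mapsto(\pi_j(g)X_j)$, and let $a_0$ be the sum of the traces.
The representations $\pi_j$ of $\Gb$ are absolutely irreducible and pairwise non-isomorphic, so $E$ is the full product of matrix algebras, and $a_0E$ contains all linear forms.
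The Lyapunov exponent of the $j$-th summand is $j\lambda$.

Assume that \eqref{eq:fixed} fails.
If $c_1$ is small enough, Theorem~\ref{thm:HS} provides $q'\leq Q^{1/10}$ and matrices $X'_j$ with entries in $\frac1{q'}\Z$ such that
\begin{equation}\label{eq:Xj}
\abs{X_j-X_j'}\ll M^{-j(1-2\eps)}\leq M^{-j}Q^{1/5}.
\end{equation}

\noindent\underline{Third step: bounding the height.}\\
We claim that each $p_j$ lies within $O(N^{-j}Q^{1/5})$ of a vector with entries in $\frac1{q'}\Z$.
This gives $Q'\ll Q^{3/10}$, contradicting \eqref{eq:Qprime}.

Note that $u_j(w)$ is a primitive integer vector.
If $M=N/\abs v$, then $w=v$, and the claim follows on multiplying \eqref{eq:Xj} by a fixed integer row vector $k$ such that $ku_j(v)=1$.
If $M=Q^{10}$, write $p_j=a_j/q+\beta_j$, with $a_j$ integral, $q\leq Q'$ and $\abs{\beta_j}\ll Q'N^{-j}$.
Then
\[
\abs{u_j(w)\beta_j}\asymp\abs{\beta_j}(N/M)^j\ll Q^{-8}.
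\]
So the rational matrices $u_j(w)a_j/q$ and $X'_j$ differ by $O(Q^{-8})$, and since $qq'\ll Q^2$, they are equal.
By primitivity, $a_j/q$ has entries in $\frac1{q'}\Z$.
Moreover, \eqref{eq:Xj} now reads $\abs{\beta_j}(N/M)^j\ll M^{-j}Q^{1/5}$, which proves the claim.
\end{proof}

\section{Minors and regularization of forms}\label{sec:alg}

This section is purely algebraic.
Its goal is Proposition~\ref{pr:regular}, which expresses a form of large strength in terms of forms whose monomials of highest order contain a multilinear form of large rank.

\subsection{Minors}
Let $r\geq2$.
We identify an $r$-linear form $T$ on $(\C^n)^r$ with its array of coefficients $(T_{a_1\dots a_r})$, and call it a \emph{tensor of size $n$}.
Its \emph{rank} is the codimension in $(\C^n)^{r-1}$ of the variety
\[
Z(T)=\{\,y=(y^1,\dots,y^{r-1})\mid T(y,e_a)=0\text{ for }a=1,\dots,n\,\},
\]
where $(e_a)$ is the standard basis.
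This is the geometric rank of \cite{KMZ}, which is implicit in \cite{Birch}.
It is invariant under $\GL_n^r$.
The equations of $Z(T)$ are homogeneous, so the affine dimension theorem applies at the origin and gives two facts.
The rank does not increase when one passes to a subtensor, and omitting $k$ of the $n$ equations lowers the codimension by at most $k$.

\begin{definition}[Minors of a polynomial]
Let $d_1,\dots,d_r$ be positive integers.
Choose monomials $\mf_a^j$, for $1\leq j\leq r$ and $1\leq a\leq n$, such that $\mf_a^j$ has degree $d_j$ and involves a single block, these $nr$ blocks being distinct.
Given a polynomial $P$, let $T_{a_1\dots a_r}$ be the coefficient of $\mf^1_{a_1}\dotsm\mf^r_{a_r}$ in $P$.
The tensor $T$ is called a \emph{minor} of $P$ of order $r$, size $n$ and type $(d_1,\dots,d_r)$.
\end{definition}

The next lemma provides a substitute for the determinant.

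\begin{lem}\label{lm:det}
Given $r\geq2$ and $\rho\in\N$, there exist $n=n(r,\rho)$ and a non-zero rational polynomial of the form
\[
h(T)=\sum_{\sigma_2,\dots,\sigma_r\in S_n}c_{\sigma_2,\dots,\sigma_r}\prod_{a=1}^nT_{a\,\sigma_2(a)\dots\sigma_r(a)}
\]
that vanishes on all tensors of size $n$ and rank at most $\rho$.
\end{lem}
\begin{proof}
By semicontinuity of the dimension, the tensors of size $\rho+1$ and rank at most $\rho$ form a Zariski closed cone, defined over $\Q$.
It does not contain the tensor $\sum_ay^1_a\dotsm y^r_a$.
Hence it satisfies a non-trivial homogeneous rational equation, of some degree $n\geq\rho+1$.

Let $W$ be the space of homogeneous polynomials of degree $n$ on tensors of size $n$ that vanish in rank at most $\rho$.
The above equation, applied to a subtensor, shows that $W\neq0$.
Moreover $W$ is defined over $\Q$ and stable under $\GL_n^r$.
By Schur--Weyl duality, $(1,\dots,1)$ is a weight of every irreducible polynomial representation of $\GL_n$ of degree $n$.
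So $W$ contains a non-zero rational vector having this weight for each of the $r$ factors, and such a vector has the required form.
\end{proof}

\begin{lem}\label{lm:dichotomy}
Let $r\geq2$, $\rho\in\N$, and let $B$ be a rational form of degree $e\leq D$ and order at most $r$.
Assume that all minors of $B$ of order $r$ and size $n(r,\rho)$ have rank at most $\rho$.
Then $B=B'+B''$, where $B'$ and $B''$ are rational forms of degree $e$, $\ord B'<r$, and $B''$ has strength $O_{d,D,\rho}(1)$.
\end{lem}
\begin{proof}
Let $h$ be given by Lemma~\ref{lm:det}.
Permuting the indices in each slot, we may assume that $\prod_aT_{a\dots a}$ occurs in $h$.
For $0\leq k\leq n$, let $h_k$ be the coefficient of $\prod_{a>k}T_{a\dots a}$ in $h$.
This is a polynomial on tensors of size $k$, and $h_0$ is a non-zero constant.
Furthermore,
\begin{equation}\label{eq:border}
h_{k+1}=T_{k+1,\dots,k+1}\,h_k+h',
\end{equation}
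where, in each monomial of $h'$, the $r$ occurrences of the index $k+1$ are spread over at least two factors.

Fix a type $(d_1,\dots,d_r)$ with sum $e$.
Let $k$ be maximal such that $h_k$ is non-zero on some minor of $B$ of this type and of size $k$; by assumption, $k<n$.
Fix such a minor, and let $I$ be the set of its $kr$ blocks.
Take monomials $\mf^1,\dots,\mf^r$ of degrees $d_1,\dots,d_r$, in $r$ distinct blocks outside $I$.
Adding them to our minor gives a minor of size $k+1$, on which $h_{k+1}$ vanishes.
By \eqref{eq:border}, the coefficient of $\mf^1\dotsm\mf^r$ in $B$ is therefore
\begin{equation}\label{eq:split}
\sum_{l}w_l\bigl((\mf^j)_{j\in J_l}\bigr)\,w'_l\bigl((\mf^j)_{j\notin J_l}\bigr).
\end{equation}
Here the number of terms is bounded in terms of $r$ and $\rho$, the $J_l$ are non-empty proper subsets of $\{1,\dots,r\}$, and the $w_l,w'_l$ are fixed rational-valued functions.
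We extend these functions by zero to tuples that meet $I$ or repeat a block.

Now multiply \eqref{eq:split} by $\mf^1\dotsm\mf^r$ and sum over all tuples of single-block monomials of degrees $d_1,\dots,d_r$.
The result is a sum of boundedly many products of two forms of positive degree.
Tuples in which a block is repeated only contribute monomials of order less than $r$.
The remaining tuples give the terms of $B$ of this type that avoid $I$.
As for the terms that meet $I$, they lie in the ideal generated by $d\,\#I$ variables, so their sum has bounded strength.
Summing over all types and dividing by $r!$, we obtain the part of $B$ of order $r$, up to a form of lower order.
\end{proof}

\subsection{Regularization}
The \emph{class} of a non-zero form is the pair $(e,r)$ consisting of its degree and its order.

\begin{prop}[Regularization]\label{pr:regular}
Given $d$, $D\geq2$ and functions $\rho_1,\dots,\rho_D\colon\N\to\N$, there exists $\rho_0$ such that every integral form $F$ of degree $D$ and strength at least $\rho_0$ can be written as
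\[
\Delta F=F_0+\Psi(F_1,\dots,F_m).
\]
Here $\Delta$ is a positive integer, $F_0,\dots,F_m$ are non-zero integral forms with $\deg F_0=D$ and $1\leq\deg F_j<D$ for $j\geq1$, and $\Psi$ is an integral polynomial, homogeneous of degree $D$ for the weights $\deg F_j$.
Moreover:
\begin{enumerate}
\item if $r\geq2$, every non-trivial rational linear combination of those $F_j$, $j\geq0$, that belong to a given class $(e,r)$ has a minor of order $r$, size $n(r,\rho_r(m))$ and rank greater than $\rho_r(m)$;
\item if $F_0$ has order $1$, it involves at least $\rho_1(m)$ blocks.
\end{enumerate}
\end{prop}
\begin{proof}
Start with $F_0=F$ and $m=0$.
Suppose that (i) fails for a combination $B$ in which $F_j$ has a non-zero coefficient, and write $B=B'+\sum_lB_lB'_l$ by Lemma~\ref{lm:dichotomy}.
Replace $F_j$ by $B'$, and add the forms $B_l,B'_l$ to the family, discarding zero forms.
It remains true that $F-F_0\in\Q[F_1,\dots,F_m]$.

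Order the classes lexicographically.
At each step, one form is replaced by forms of smaller classes, whose number is bounded in terms of the current value of $m$.
By K\"onig's lemma, the process stops after a bounded number of steps, and $m$ stays bounded in terms of $d$, $D$ and the functions $\rho_r$.

The form $F-F_0$ has strength at most $m$, because $\deg F_j<D$ for $j\geq1$.
If $F_0$ is zero, or involves fewer than $\rho_1(m)$ blocks, then $F$ has strength at most $m+d\rho_1(m)$.
This is excluded when $\rho_0$ is large enough.
It remains to clear denominators.
\end{proof}

\section{From one variable to many variables}\label{sec:transfer}

We now prove Theorem~\ref{thm:transfer}.
Throughout the section, the measures $\nu_i$ satisfy its assumptions; taking $P=0$ shows that they have mass at most $A$.
We write $\int\cdot\dd\nu$ for the integral over the blocks under consideration.
Implied constants may depend on $A$, $F$, $s$ and the auxiliary forms.
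It is essential, however, that the exponents do not depend on $s$.

\subsection{Two lemmas on exponential sums}
The first lemma says that a phase of small height is a superposition of linear phases, at a small cost.

\begin{lem}\label{lm:linearize}
Let $Q\geq1$, and let $y\in\Z^n$ range over a box $\abs{y_j}\ll N^{e_j}$.
Let $P=\frac1qP_1+P_2$, where $q\ll Q$, $P_1$ is an integral polynomial, and $P_2$ is a real polynomial of bounded degree whose terms are all $O(Q)$ on this box.
Then there is a complex measure $\omega$ on $\R^n$, of total variation $O(Q^{2n})$, such that $e(P(y))=\int e(\theta\cdot y)\dd\omega(\theta)$ on the box.
\end{lem}
\begin{proof}
The function $e(P_1/q)$ is periodic modulo $q$, and its $q^n$ Fourier coefficients are bounded by $1$.
View $e(P_2)$ as a function of the variables $y_j/N^{e_j}$, and multiply it by a fixed smooth cutoff equal to $1$ on the rescaled box.
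Its derivatives of order $l$ are $O(Q^l)$.
So its Fourier transform is $O(\min(1,Q/\abs\xi)^{n+1})$, and has $L^1$ norm $O(Q^n)$.
\end{proof}

The second lemma replaces Weyl differencing.

\begin{lem}[Multilinear estimate]\label{lm:multi}
There exists $\kappa=\kappa(d,D,c)$ such that the following holds.
Let $2\leq r\leq D$, and let $R$ be a real polynomial in $nr$ blocks, of degree at most $D$ and order at most $r$, such that $\abs{\int e(R)\dd\nu}\geq\delta>0$.
Let $T$ be a minor of $R$ of order $r$, size $n$ and type $(d_1,\dots,d_r)$.

Then there are positive integers $q_a,L_a$, for $1\leq a\leq n$, such that $\prod_aq_aL_a\ll\delta^{-\kappa}$, with the following property.
For all $Y\geq1$ and all positive integers $h_1,\dots,h_{r-1}$ with $h_jY\leq N^{d_j}$, the inequalities
\begin{equation}\label{eq:small}
\norm{q_a\,h_1\dotsm h_{r-1}\,T(y,e_a)}\leq2^rL_aN^{-d_r},\qquad 1\leq a\leq n,
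\end{equation}
hold for a proportion $\gg\delta^\kappa$ of the integer points $y\in[-Y,Y]^{n(r-1)}$.
\end{lem}
\begin{proof}
\underline{First step: flat convolution powers.}\\
Let $u(x)\in\Z^M$ be the vector of all non-constant monomials of degree at most $D$ in $x\in\Z^d$, and let $\Bc=\{z\in\Z^M\mid\forall\mf,\ \abs{z_\mf}\leq N^{\deg\mf}\}$.
Fix an integer $k\geq\frac{M+6}{2c}$, and let $\lambda_i$ be the image of $\nu_i^{\otimes2k}$ under the map
\[
(w_1,w_1',\dots,w_k,w'_k)\mapsto\sum_{l=1}^k\bigl(u(w_l)-u(w'_l)\bigr).
\]
Identifying $\xi\in(\R/\Z)^M$ with the polynomial $\xi\cdot u$, we get from \eqref{eq:weylhyp}
\begin{equation}\label{eq:hatlambda}
0\leq\hat\lambda_i(\xi)\ll\hgt(\xi)^{-M-6}.
\end{equation}
For $t\geq 1$, the set $\{\hgt(\xi)\leq t\}$ has measure $O(t^{M+1}/\#\Bc)$.
Hence $\int\hat\lambda_i\ll1/\#\Bc$.
By Fourier inversion, $\lambda_i$ is at most a constant multiple of the uniform probability on the box $\Bc'$ obtained by dilating $\Bc$ by a suitable constant.

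\noindent\underline{Second step: the inequalities of Cauchy--Schwarz and H\"older.}\\
The minor $T$ divides the blocks into $r$ groups of size $n$.
Since $\ord R\leq r$, a monomial of $R$ that involves every group involves exactly one block from each.
So the sum of these terms of $R$ is an $r$-linear form $T^*$ on $(\R^{Mn})^r$, evaluated at the vectors $u(x_i)$.
The tensor $T$ is a subtensor of $T^*$.

Applying the Cauchy--Schwarz inequality once for each group eliminates all other terms, and gives
\[
\delta^{2^r}\ll\int e\bigl(T^*(z^1,\dots,z^r)\bigr).
\]
Here each $z^j$ has one component for each block $i$ of the $j$-th group, and the integral is taken against the product of the images of $\nu_i\otimes\nu_i$ under $(w,w')\mapsto u(w)-u(w')$.
The integral over a single $z^j$ is a product of non-negative Fourier coefficients.
Raising it to the power $k$ amounts to replacing the measures in that group by the $\lambda_i$.
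We do so for $j=1,\dots,r$ in turn, using H\"older's inequality, which replaces $\delta^{2^r}$ by $\delta^{(2k)^r}$.

Set $\kappa=(2k)^D$.
Now integrate over $z^r$, and bound the other measures by uniform ones.
We find
\[
\delta^\kappa\ll\mathbb E_z\prod_{a=1}^n\hat\lambda_{i(a)}(\xi_a(z)),
\]
where $z=(z^1,\dots,z^{r-1})$ is uniform in $(\Bc')^{n(r-1)}$, $i(a)$ is the block of $\mf^r_a$, and $\xi_a(z)$ is the linear form that $T^*(z,\cdot)$ induces on that block.
Let $t_a(z)$ be the coordinate of $\xi_a(z)$ corresponding to $\mf_a^r$.
By \eqref{eq:hatlambda},
\[
\hat\lambda_{i(a)}(\xi_a(z))\ll\sum_{q,L\geq1}(qL)^{-3}\,\mathbf 1\bigl[\norm{qt_a(z)}\leq LN^{-d_r}\bigr].
\]
As $\sum(qL)^{-2}$ converges, there are integers $q_a,L_a$ such that
\[
\mathbb P_z\bigl[\forall a,\ \norm{q_at_a(z)}\leq L_aN^{-d_r}\bigr]\gg\delta^\kappa\prod_aq_aL_a.
\]
In particular $\prod_aq_aL_a\ll\delta^{-\kappa}$, and this probability is $\gg\delta^\kappa$.

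\noindent\underline{Third step: passing to progressions.}\\
For $y\in\Z^n$ and $j<r$, let $\iota_j(y)\in\Z^{Mn}$ have coordinate $h_jy_a$ at the monomial $\mf_a^j$, and all other coordinates zero.
The progression $\iota_j([0,Y]^n)$ is contained in $\Bc^n$.
So the uniform measure on $(\Bc')^n$ is at most a constant times an average of uniform measures on translates of this progression.

Fix all variables but $z^j$, and suppose that the inequalities hold for a proportion $p$ of $(\Bc')^n$.
Then they hold for a proportion $\gg p$ of some translate of the progression.
Since $t_a$ is linear in $z^j$, subtracting one solution from the others shows that, with doubled right-hand side, they hold at $z^j=\iota_j(y^j)$ for a proportion $\gg p$ of $y^j\in[-Y,Y]^n$.
Doing this for $j=1,\dots,r-1$ yields \eqref{eq:small}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:transfer}}
We first fix the parameters, as functions of an integer $m\geq0$.
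Let $K_1=K+2m+1$, $\eta_1=\frac12$ and $\rho_1=s_1=\lceil(K_1+1)/c\rceil$.
For $r=2,\dots,D$, define successively
\begin{gather*}
\eta_r=\min\Bigl(\frac{\eta_{r-1}}2,\frac1{2ds_{r-1}}\Bigr),\qquad
\zeta_r=\frac{\eta_r}{10D^2(m+2)},\\
\rho_r=\Bigl\lceil\frac{2\kappa K_1}{\zeta_r}\Bigr\rceil+2,\qquad
s_r=r\,n(r,\rho_r).
\end{gather*}
Let $\rho_0$ be given by Proposition~\ref{pr:regular} for these functions $\rho_r$, and write $\Delta F=F_0+\Psi(F_1,\dots,F_m)$ accordingly.
From now on, $m$ has this value.

Set $Q=H(\alpha)$.
We assume that $\abs{\int e(\alpha F)\dd\nu}\geq Q^{-K}$, and derive a contradiction when $Q$ is large.
Let $\theta_0=\alpha/\Delta$, so that $H(\theta_0)\asymp Q$.
Applying Lemma~\ref{lm:linearize} to the polynomial $\theta_0\Psi$ in the $m$ variables $F_j(x)$, we find real numbers $\theta_1,\dots,\theta_m$ such that
\begin{equation}\label{eq:theta}
\absBig{\int e\Bigl(\sum_{j=0}^m\theta_jF_j\Bigr)\dd\nu}\gg Q^{-K-2m}.
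\end{equation}
We shall prove the following assertion by descending induction on $r=D,\dots,2$.
\begin{itemize}
\item[$(\mathrm A_r)$] There is a positive integer $q\ll Q^{\eta_r}$ such that $\theta_j\in\frac1q\Z+O(Q^{\eta_r}N^{-\deg F_j})$ for every $j\geq0$ with $\ord F_j\geq r$.
\end{itemize}
By convention, $(\mathrm A_{D+1})$ is the empty statement.

\noindent\underline{First step: removing the forms of higher order.}\\
Let $1\leq r\leq D$, assume $(\mathrm A_{r+1})$, and choose any $s_r$ blocks.
We may fix the values of all other blocks so that \eqref{eq:theta} persists.
By $(\mathrm A_{r+1})$, Lemma~\ref{lm:linearize} applies to $\sum_{\ord F_j>r}\theta_jF_j$, as a polynomial in the $ds_r$ remaining variables.
The cost is $O(Q^{2ds_r\eta_{r+1}})=O(Q)$.
Therefore
\begin{equation}\label{eq:R}
\absBig{\int e(R)\dd\nu}\gg Q^{-K_1},
\end{equation}
where $R$ is the sum of a linear form and of the polynomial $\sum_{\ord F_j\leq r}\theta_jF_j$, with the other blocks specialized.
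Note that $\ord R\leq r$.
Moreover, if $r\geq2$, the terms of order $r$ of $R$ are exactly those terms of order $r$ of $\sum_{\ord F_j=r}\theta_jF_j$ that involve only the chosen blocks.

\noindent\underline{Second step: approximate relations.}\\
Let $r\geq2$ and assume $(\mathrm A_{r+1})$.
Fix a degree $e$, and suppose that the set $J$ of indices of the forms of class $(e,r)$ has $\ell\geq1$ elements.
Write $\theta=(\theta_j)_{j\in J}$ and $Y=Q^{\zeta_r}$.
Since $Q\leq N^D$, we have
\begin{equation}\label{eq:Y}
Y^{10D(m+2)}\leq N^{1/4}.
\end{equation}
We claim that to every non-zero $\gamma\in\Q^J$ one can attach a type $(d_1,\dots,d_r)$, with sum $e$, having the following property.
For every product $h=h_1\dotsm h_{r-1}$ of positive integers $h_j\leq N^{d_j}/Y$, there is $\mathbf n\in\Z^J$ such that
\begin{equation}\label{eq:relation}
\gamma\cdot\mathbf n\neq0,\qquad\abs{\mathbf n}\ll Y^r,\qquad\norm{h\,\theta\cdot\mathbf n}\ll YN^{-d_r},
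\end{equation}
with constants independent of $\gamma$.

Indeed, by Proposition~\ref{pr:regular}, the form $\sum_{j\in J}\gamma_jF_j$ has a minor of size $n=n(r,\rho_r)$ and rank greater than $\rho_r$.
Let $T_j$ be the minor of $F_j$ defined by the same monomials.
Apply the first step to the $s_r$ blocks involved.
The corresponding minor of $R$ is $\sum_{j\in J}\theta_jT_j$, so we may apply Lemma~\ref{lm:multi} to it, with $\delta\gg Q^{-K_1}$.

Put $\tau=\kappa K_1/\zeta_r$, so that $\delta^\kappa\gg Y^{-\tau}$.
Call an index $a$ \emph{good} if $q_aL_a\leq Y$.
Since $\prod q_aL_a\ll Y^\tau$, all but at most $\tau+1$ indices are good.
So the equations
\[
\sum_{j\in J}\gamma_jT_j(y,e_a)=0,\qquad a\text{ good},
\]
define a variety of codimension at least $\rho_r-\tau-1\geq\tau+1$.
It contains a proportion $O(Y^{-\tau-1})$ of the integer points of $[-Y,Y]^{n(r-1)}$, with a constant depending only on $n$ and $r$ \cite[Lemma~3.1]{Birch}.
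But \eqref{eq:small} holds for a proportion $\gg Y^{-\tau}$ of these points.
Hence some solution $y$ of \eqref{eq:small} fails the above equation for some good $a$, and $\mathbf n=\bigl(q_aT_j(y,e_a)\bigr)_{j\in J}$ satisfies \eqref{eq:relation}.
The constants are uniform, because there are only finitely many ways to choose the monomials of a minor.

\noindent\underline{Third step: proof of $(\mathrm A_r)$.}\\
First take $h=1$ in \eqref{eq:relation}.
Choosing each time $\gamma$ orthogonal to the vectors already found, we get $\ell$ linearly independent vectors $\mathbf n$.
By Cramer's rule,
\[
\theta=\frac{\mathbf a}q+\beta,\qquad\mathbf a\in\Z^J,\quad q\ll Y^{r\ell},\quad\abs\beta\ll Y^{r\ell}/N.
\]
We now improve the bound on $\beta$, assuming $\beta\neq0$.
Given $\gamma$ and its type, \eqref{eq:Y} allows us to choose the $h_j$ so that $q$ divides $h_1$ and
\[
h\asymp\min\Bigl(\frac{N^{e-d_r}}{Y^{r-1}},\ \frac1{Y^{r+1}\abs\beta}\Bigr).
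\]
For the resulting vector $\mathbf n$, we have $h\,\theta\cdot\mathbf n\equiv h\,\beta\cdot\mathbf n\bmod1$ and $\abs{h\,\beta\cdot\mathbf n}\ll1/Y$.
So \eqref{eq:relation} gives
\[
\abs{\beta\cdot\mathbf n}\ll\frac{Y}{hN^{d_r}}\ll\frac{Y^r}{N^e}+\frac{Y^{r+2}}N\abs\beta.
\]
As before, we may choose $\ell$ such vectors that are linearly independent, and Cramer's rule yields
\[
\abs\beta\ll\frac{Y^{r\ell}}{N^e}+\frac{Y^{r\ell+2}}N\abs\beta.
\]
By \eqref{eq:Y}, the last term can be absorbed, and $\abs\beta\ll Y^{r\ell}N^{-e}$.

The product of the denominators $q$ over all degrees $e$ is $O(Y^{r(m+1)})=O(Q^{\eta_r/2})$.
Multiplying it by the denominator in $(\mathrm A_{r+1})$, we obtain $(\mathrm A_r)$.

\noindent\underline{Fourth step: conclusion.}\\
If $\ord F_0\geq2$, then $(\mathrm A_2)$ shows that $H(\theta_0)\ll Q^{2\eta_2}\leq Q^{1/2}$, which is absurd.

If $\ord F_0=1$, apply the first step with $r=1$ to $\rho_1$ blocks occurring in $F_0$.
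Then $R=\sum_iP_i(x_i)$, and the integral in \eqref{eq:R} factors.
As $F_0$ is the only form of degree $D\geq2$ in the family, the part of degree $D$ of each $P_i$ is $\theta_0$ times a fixed non-zero integral form.
By \eqref{eq:lead} and \eqref{eq:weylhyp}, each factor is $O(Q^{-c})$.
Thus $Q^{-K_1}\ll Q^{-c\rho_1}\leq Q^{-K_1-1}$, a contradiction again.
\qed

\section{Major arcs and local conditions}\label{sec:major}

We return to the setting of Section~\ref{sec:weyl}.
We first determine the distribution of the random walk simultaneously at the real and finite places, and deduce the asymptotic formula.
We then check that its main term is positive under the assumptions of Theorem~\ref{thm:main}.

\subsection{The asymptotic formula}
Let $\widehat\Sigma$ be the closure in $\Gb(\widehat\Z)$ of the semigroup generated by $\Sigma$.
It is a compact group, and it is open by the strong approximation theorem \cite{MVW,Weisfeiler}.
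Let $\sigma_f$ be the $\widehat\Sigma$-invariant probability measure on the orbit $\widehat\Sigma v\subset\widehat\Z^d$.

Zariski dense subsemigroups of $\Gb(\R)$ are strongly irreducible and proximal \cite{GM}.
So $\mu$ has a unique stationary probability measure on the projective space, which we view as a measure $\nu_\mu$ on the unit vectors of $\Kc$.
Define $\sigma_\infty$ by
\[
\int\phi\dd\sigma_\infty=\frac1\lambda\iint_0^\infty\phi(t\xi)\frac{\dd t}t\dd\nu_\mu(\xi).
\]
Its support $\Cc_\Sigma\subset\R^d\setminus\{0\}$ is a $\Sigma$-invariant cone, hence Zariski dense.

The renewal theorem of Kesten \cite{Kesten}, in the form given by Guivarc'h and Le Page \cite[Theorem~B]{GL}, says that for every $w\in\Kc\setminus\{0\}$ and $\phi\in C_c(\R^d\setminus\{0\})$,
\begin{equation}\label{eq:renewal}
\lim_{N\to\infty}\sum_{n\geq0}\int\phi(gw/N)\dd\mu^{*n}(g)=\int\phi\dd\sigma_\infty.
\end{equation}
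It is valid for every $\mu$ with a finite exponential moment whose support generates a Zariski dense subgroup and preserves $\Kc$.
(It is stated there for even functions, which suffices because $\Kc\cap(-\Kc)=\{0\}$.)

\begin{lem}\label{lm:adelic}
For every $\phi\in C_c(\R^d\setminus\{0\})$ and every locally constant function $\psi$ on $\widehat\Z^d$,
\[
\lim_{N\to\infty}\sum_xU(x)\phi(x/N)\psi(x)=\int\phi\dd\sigma_\infty\int\psi\dd\sigma_f.
\]
\end{lem}
\begin{proof}
Suppose that $\psi$ is periodic modulo $q$, and let $\Sigma_q$ be the finite group generated by $\Sigma$ modulo $q$.
Let $\mu_q$ be the law of $g_n\dotsm g_1$ at the first time $n\geq1$ when it is trivial in $\Sigma_q$.
This measure has a finite exponential moment, and its support generates a Zariski dense subgroup.

Fix $\gamma\in\Sigma_q$, and consider only the times at which $g_n\dotsm g_1$ reduces to $\gamma$.
After the first such time, which is almost surely finite, the corresponding positions $v_n$ follow the random walk defined by $\mu_q$.
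By \eqref{eq:renewal} for $\mu_q$ and dominated convergence, the contribution of these times to $\sum_xU(x)\phi(x/N)$ has a limit, which does not depend on $\gamma$.
By \eqref{eq:renewal} for $\mu$, this limit is $\frac1{\#\Sigma_q}\int\phi\dd\sigma_\infty$.
Multiply by $\psi(\gamma v)$ and sum over $\gamma$.
\end{proof}

Given non-negative functions $\phi_1,\dots,\phi_s\in C_c^\infty(\R^d\setminus\{0\})$, we write $\phi=\phi_1\otimes\dots\otimes\phi_s$ and
\[
\mathcal R_N(b)=\sum_{F(x_1,\dots,x_s)=b}\ \prod_{i=1}^sU(x_i)\phi_i(x_i/N).
\]

\begin{thm}[Asymptotic formula]\label{thm:HL}
Given $D\geq1$, there exists $\rho_0=\rho_0(\Sigma,D)$ such that the following holds.
Let $F$ be an integral form of degree $D$ on $(\Z^d)^s$.
Assume that $D\geq2$ and $F$ has strength at least $\rho_0$, or that $F$ has order $1$ and involves at least $\rho_0$ blocks.
Then $F_*(\sigma_f^{\otimes s})$ has a continuous density $\Sf$ with respect to the Haar probability on $\widehat\Z$, $F_*(\phi\,\sigma_\infty^{\otimes s})$ has a continuous density $\Jf$ on $\R$, and as $N\to\infty$, uniformly in $b\in\Z$,
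\[
N^D\,\mathcal R_N(b)=\Sf(b)\,\Jf(b/N^D)+o(1).
\]
\end{thm}
\begin{proof}
Let $S(\alpha)=\int e(\alpha F)\dd\nu_{N,\phi_1}\dotsm\dd\nu_{N,\phi_s}$, so that
\[
\mathcal R_N(b)=\int_{\R/\Z}S(\alpha)e(-b\alpha)\dd\alpha.
\]
If $\rho_0$ is large enough, then
\begin{equation}\label{eq:minor}
\abs{S(\alpha)}\ll H(\alpha)^{-3}.
\end{equation}
In the first case, this is Theorem~\ref{thm:transfer} combined with Proposition~\ref{pr:weyl}.
In the second, the integral factors, and Proposition~\ref{pr:weyl} and \eqref{eq:lead} suffice.
The set $\{H(\alpha)\leq Q\}$ has measure $O(Q^2N^{-D})$.
Hence its complement contributes $O(Q^{-1})$ to $N^D\mathcal R_N(b)$.

Fix $Q$.
For large $N$, the set $\{H(\alpha)\leq Q\}$ is the disjoint union of the arcs $\alpha=a/q+t/N^D$, with $q\leq Q$, $a\in(\Z/q\Z)^\times$ and $\abs t\leq Q/q$.
On such an arc, $H(\alpha)=q\max(1,\abs t)$.
By Lemma~\ref{lm:adelic}, uniformly in $t$,
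\[
S\Bigl(\frac aq+\frac t{N^D}\Bigr)\longrightarrow S_f(a/q)\,S_\infty(t),
\]
where $S_f(a/q)=\int e(aF/q)\dd\sigma_f^{\otimes s}$ and $S_\infty(t)=\int e(tF)\phi\dd\sigma_\infty^{\otimes s}$.
Passing to the limit in \eqref{eq:minor}, first with $q=1$, then with $t=0$ and some $\phi$ such that $S_\infty(0)>0$, we get
\begin{equation}\label{eq:complete}
\abs{S_\infty(t)}\ll\max(1,\abs t)^{-3}\quad\text{and}\quad\abs{S_f(a/q)}\ll q^{-3}.
\end{equation}
So the two measures have integrable Fourier transforms, and their densities are
\[
\Sf(b)=\sum_{q\geq1}\sum_{a\in(\Z/q\Z)^\times}S_f(a/q)e(-ab/q),\qquad\Jf(\tau)=\int_\R S_\infty(t)e(-t\tau)\dd t.
\]
To conclude, let $N\to\infty$ and then $Q\to\infty$.
\end{proof}

\subsection{Positivity of the densities}
Although $\sigma_\infty$ is in general singular, it is smooth in the radial direction, and this is enough for our purpose.
For $y\in(\R^d)^s$, denote by $y^{i,t}$ the point obtained by multiplying $y_i$ by $t$.

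\begin{lem}\label{lm:positive}
Let $F$ be as in Theorem~\ref{thm:HL}.
\begin{enumerate}
\item If $z\in(\widehat\Sigma v)^s$ is such that $\nabla F(z)$ is non-zero in $\Z_p^{sd}$ for every prime $p$, then $\Sf(F(z))>0$.
\item Let $y\in\Cc_\Sigma^s$ and $0<t_0<t_1$. If $F-\tau$ has opposite signs at $y^{i,t_0}$ and $y^{i,t_1}$, and if $\phi>0$ on the segment joining them, then $\Jf(\tau)>0$.
\item If $y\in\Cc_\Sigma^s$ satisfies $F(y)\neq0$ and $\phi(y)>0$, then $\Jf(F(y))>0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Choose $q_1$ such that $\widehat\Sigma$ contains the principal congruence subgroup of level $q_1$.
Then $\sigma_f$ is the product of a measure on $\prod_{p\mid q_1}\Z_p^d$ and of the uniform measures on the primitive vectors of $\Z_p^d$, for $p\nmid q_1$.
Each factor is a multiple of the restriction of the Haar measure to a compact open set.
Accordingly, $\Sf=\Sf_{q_1}\prod_{p\nmid q_1}\Sf_p$ is a product of local densities, and \eqref{eq:complete} gives $\Sf_p=1+O(p^{-2})$.
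Each local density is positive at $F(z)$ by Hensel's lemma, because $F$ is a submersion at $z$.

(ii) The assumptions remain valid for $y'$ in a neighborhood of $y$, and this neighborhood has positive measure.
For such $y'$, the function $t\mapsto F(y'^{\,i,t})-\tau$ is uniformly Lipschitz and vanishes in $[t_0,t_1]$.
So for small $\eps$, it is less than $\eps$ in absolute value on an interval of length $\gg\eps$.
By the definition of $\sigma_\infty$, the set $\{\abs{F-\tau}<\eps\}$ has measure $\gg\eps$ for $\phi\,\sigma_\infty^{\otimes s}$.
Since $\Jf$ is continuous, $\Jf(\tau)>0$.

(iii) By Euler's identity, one of the functions $t\mapsto F(y^{i,t})$ has non-zero derivative at $t=1$, so (ii) applies.
\end{proof}

If $F$ is nonsingular, the condition in (i) always holds, because $z$ is non-zero at every prime.
By compactness, $\Sf$ is then bounded away from zero on $F((\widehat\Sigma v)^s)$.

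\subsection{From semigroups to groups}
Let now $\Gamma$ be as in the introduction.
We use standard facts on proximal elements and limit sets, for which we refer to \cite{BQ}.
In particular, the image of $\Cc$ in projective space is the unique minimal closed $\Gamma$-invariant set, and $\Cc_\Sigma\subset\Cc$ whenever $\Sigma\subset\Gamma$.

\begin{lem}\label{lm:cones}
\begin{enumerate}
\item There is a finite set $\Sigma\subset\Gamma$ generating a Zariski dense subgroup, and a cone $\Kc$ satisfying \eqref{eq:cone}, such that every non-zero $\Gamma$-orbit meets $\Kc\cup(-\Kc)$.
\item Every non-empty open subset of $\Cc\setminus\{0\}$ is Zariski dense in $\R^d$.
\item Under the assumption on $\Gamma$ made in Theorem~\ref{thm:main}(ii), the set $\Gamma_1\Cc_\Sigma$ is dense in $\Cc$ for every finite index subgroup $\Gamma_1$ of $\Gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $\gamma\in\Gamma$ be proximal, with positive dominant eigenvalue $\Lambda$.
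Then $\Lambda^{-n}\gamma^n$ converges to a projection $x\mapsto\ell(x)w$, with $\ell(w)=1$.
Let $\Kc=\{x\mid\abs{x-\ell(x)w}\leq\ell(x)\}$, and let $\Gamma^+$ be the semigroup of all $g\in\Gamma$ such that $g$ or $-g$ preserves $\Kc$ and at least doubles the norm on it.

For large $n$, this semigroup contains $\gamma^n$, and also $\gamma^na\gamma^n$ for any given $a\in\Gamma$ with $\ell(aw)\neq0$.
Its Zariski closure is a group, so it contains $\gamma$ and all such $a$, and therefore equals $\Gb$.
The squares of the elements of $\Gamma^+$ are thus Zariski dense, and they satisfy \eqref{eq:cone}.
Since $\Gb$ is almost simple, finitely many of them generate a Zariski dense subgroup.
Finally, a non-zero orbit contains a vector $x$ with $\ell(x)\neq0$, and $\gamma^nx\in\pm\Kc$ for large $n$.

(ii) We may replace the open set by the union of the lines it meets, as this does not change its Zariski closure.
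By minimality and compactness, finitely many translates of it cover $\Cc\setminus\{0\}$, which is Zariski dense.

(iii) Let $\Cc'$ be the closure of $\Gamma_1\Cc_\Sigma$.
As $\Gamma_1$ is irreducible, every non-zero closed $\Gamma_1$-invariant cone contains a half of each attracting line.
So it suffices to show that $\Cc'\cap(-\Cc')\neq\{0\}$.

Assume the contrary, and take $\gamma\in\Gamma_1$, $\ell$ and $w$ as in (i).
Since $\ell(x)w\in\Cc'$ for all $x\in\Cc'$, the form $\ell$ does not change sign on $\Cc'$.
The closed convex hull of $\Cc'$ is then a proper $\Gamma_1$-invariant convex cone, and by irreducibility it contains no line.
By assumption, this forces $\Gb=\Sp_d$; let $\varpi$ be the symplectic form.
Then $\gamma^{-1}$ is proximal, and $\ell$ is proportional to $\varpi(\cdot,w')$, where $w'\in\Cc'$ spans the attracting line of $\gamma^{-1}$.
So $\varpi(gw',g'w')$ does not change sign as $g,g'$ range over $\Gamma_1$.
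By antisymmetry it vanishes identically, which is impossible since $\Gamma_1w'$ spans $\R^d$.
\end{proof}

Fix $\Sigma$ and $\Kc$ as in the lemma.
Replacing $v$ by another point of $\Oc$, and $\Kc$ by $-\Kc$ if necessary, we may assume that $v\in\Kc$.
The Green function $U$ is then supported on $\Oc$.
The closure $\widehat\Oc$ of $\Oc$ in $\widehat\Z^d$ is a finite union of sets $g\widehat\Sigma v$, with $g\in\Gamma$.
By compactness, $b$ is admissible if and only if $b\in F(\widehat\Oc^s)$.

For $g=(g_1,\dots,g_s)\in\Gamma^s$, set $F^g(x)=F(g_1x_1,\dots,g_sx_s)$.
This form is nonsingular if $F$ is, and takes the same values on $\Oc^s$.
We take $s_0=2\max(\rho_0(\Sigma,D),d+1)$, so that Theorem~\ref{thm:HL} applies to $F^g$ for all nonsingular $F$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) There is a finite set of $g\in\Gamma^s$ such that every admissible $b$ lies in one of the sets $F^g((\widehat\Sigma v)^s)$.
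For each of them, $F^g$ is non-negative and not identically zero on $\Cc_\Sigma^s$, so it takes the value $1$ there.
By Lemma~\ref{lm:positive}, we may choose $\phi$ so that $\Jf(1)>0$, and $\Sf(b)$ is bounded away from zero on $F^g((\widehat\Sigma v)^s)$.
Theorem~\ref{thm:HL} for $F^g$, with $N=b^{1/D}$, gives $\mathcal R_N(b)>0$ when $b$ is large.

(ii) Choose $y,y'\in(\Cc\setminus\{0\})^s$ with $F(y)>0>F(y')$.
Pass from $y$ to $y'$ in $2s$ steps, replacing $y_1$ by $0$ and then by $y_1'$, then $y_2$ by $0$ and then by $y'_2$, and so on.
The form $F$ has strength greater than $d$, so it does not vanish identically on any subspace $\{x_i=0\}$.
By Lemma~\ref{lm:cones}(ii), we may perturb $y$ and $y'$ so that $F$ is non-zero at all the intermediate points.
Then $F$ changes sign at one of the steps.
Hence there are $\tilde y\in(\Cc\setminus\{0\})^s$, an index $i$ and $0<t_0<t_1$ such that $F$ has opposite signs at $\tilde y^{i,t_0}$ and $\tilde y^{i,t_1}$.
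This is an open condition on $\tilde y$.

Write $b=F(z)$, with $z_j\in g_j\widehat\Sigma v$ for each $j$.
We are free to multiply $g_j$ on the right by any element of the finite index subgroup $\Gamma_1=\Gamma\cap\widehat\Sigma$.
By Lemma~\ref{lm:cones}(iii), after a small perturbation of $\tilde y$, we may therefore assume that $\tilde y_j\in g_j\Cc_\Sigma$ for all $j$.
Lemma~\ref{lm:positive}, applied to $F^g$, then gives $\Sf(b)>0$ and $\Jf(0)>0$ for a suitable $\phi$.
By Theorem~\ref{thm:HL}, for every large $N$, there is a solution of \eqref{eq:main} of norm $\asymp N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:primes}]
By compactness, there are $g\in\Gamma^s$ and $z\in(\widehat\Sigma v)^s$ such that $F^g(z)\in\widehat\Z^\times$.
The density $\Sf$ attached to $F^g$ is positive at this point.
By continuity, it is bounded away from zero on some residue class $a\bmod q$ with $\gcd(a,q)=1$.

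Let $P$ be a non-zero polynomial on $\R^{sd}$, and let $P_0$ be the homogeneous part of highest degree of $P^g$.
Choose $y\in\Cc_\Sigma^s$ such that $F^g(y)=\epsilon\in\{\pm1\}$ and $P_0(y)\neq0$.
Choose $\phi$ such that $\phi(y)>0$ and $P_0$ does not vanish on its support.
Then $\Jf(\epsilon)>0$.
By Dirichlet's theorem, there are arbitrarily large primes $p$ with $\epsilon p\equiv a\bmod q$.
For such $p$, Theorem~\ref{thm:HL} with $N=p^{1/D}$ gives $x\in\Oc^s$ with $F^g(x)=\epsilon p$ and $\phi(x/N)>0$.
If $p$ is large, then $P^g(x)\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:waring}]
Let $F=f(x_1)+\dots+f(x_s)$, with $s=\rho_0(\Sigma,D)$.
Choose $w$ in the support of $U$ with $f(w)\neq0$, and let $z=(w,\dots,w)$.
By Euler's identity, $\nabla F(z)\neq0$, so $\Sf$ is bounded away from zero on some residue class $F(z)+q\Z$.
The form $f$ is non-negative on $\Cc_\Sigma$, whose points are limits of positive multiples of points of $\Oc$, and it does not vanish identically there.
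So we may arrange that $\Jf(1)>0$.
By Theorem~\ref{thm:HL}, all large integers in $F(z)+q\Z$ are sums of $s$ elements of $f(\Oc)$.
Finally, every multiple of $\gcd f(\Oc)$ is congruent modulo $q$ to $F(z)$ plus a sum of at most $q$ elements of a fixed finite subset of $f(\Oc)$.
\end{proof}

\end{document}
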